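\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Mf}{\mathfrak M}
\newcommand{\one}{\mathbf 1}
\newcommand{\Lg}{(\partial_t+\Lambda^\gamma)}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
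\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Com}{Com}

\title[Fractional SBE in the Optimal Range]{A Priori Estimates and Global Solutions for Fractional Stochastic Burgers Equations in the Optimal Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation
$\Lg u=\partial_x(u^2)+|\partial_x|^{1-\alpha}\xi$
on the circle, with $1<\gamma\le2$ and $\xi$ space--time white noise, for
\[
 \alpha>\max\Bigl\{\frac{5-3\gamma}2,\frac{5-3\gamma}4\Bigr\}.
\]
The first threshold is scaling criticality and the second is variance blow-up. We prove $L^r$ and H\"older a priori bounds which, at positive times, depend on the initial datum only through its mean. The mollified solutions converge to a global flow. We also prove that these conclusions fail for every other $\alpha$. No tree expansion is used. A single random distribution controls the linearized equation and is estimated by the Maurey--Pisier inequality, and a multiscale Oleinik estimate closes the nonlinear bound.
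\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\T=\R/\mathbb Z$, and let $\Lambda^s=|\partial_x|^s$ be the Fourier multiplier $|2\pi n|^s$, taken to be zero at $n=0$. This paper concerns the fractional stochastic Burgers equation
\begin{equation}\label{eq:sbe}
 \Lg u=\partial_x(u^2)+\Lambda^{1-\alpha}\xi,\qquad 1<\gamma\le2,
\end{equation}
with $\xi$ a white noise on $\R\times\T$. For $(\gamma,\alpha)=(2,0)$ it describes the slope of a KPZ interface. Put
\[
 \delta:=\gamma-1,\qquad q:=\alpha+\frac{3\gamma-5}2 .
\]
The solution $X$ of the linear equation with $X(0)=0$ has any spatial regularity below $q-\delta$, while $C^{-\delta}$ is the critical space of the deterministic equation. So \eqref{eq:sbe} is subcritical when $q>0$. In addition, the Wick square of $X$ has finite variance as a space--time distribution only when $q>-\alpha$. Ji \cite{Ji} obtained a priori bounds for $q>\max\{1-\gamma/2,\gamma/6\}$ and asked whether such bounds survive for rougher forcing. We show that the two conditions $q>0$ and $q>-\alpha$ suffice, and that both are needed.

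To be precise, fix an even Schwartz function $\phi$ of unit mass and let $\xi^\eps$ be the spatial mollification of $\xi$ with multiplier $\widehat\phi(\eps n)$. Let $\Phi^\eps_{s,t}$ be the solution map of \eqref{eq:sbe} with noise $\xi^\eps$, let $X^\eps$ be the corresponding linear solution, and set $U^\eps(t):=\Phi^\eps_{0,t}0$. Our state space is
\[
 \Xc:=\{a+\partial_xh:\ a\in\R,\ h\in C(\T)\},\qquad
 \norm{a+\partial_xh}_\Xc:=|a|+\osc h .
\]
It contains $L^1$ and $C^s$ for $s>-1$. The maps $\Phi^\eps_{s,t}$ extend from smooth data to $\Xc$ by Lemma~\ref{lem:classical}, and they preserve the spatial mean $\bar u_0$ of the datum $u_0$. By a solution of \eqref{eq:sbe} we mean the limit of the mollified solutions.

\subsection{Related Literature}

For $\gamma=2$ and $\alpha=0$, pathwise solutions were constructed in \cite{Hai13,GP17}; see \cite{ZZZ} for the real line and \cite{PV} for bounds on the height that are uniform in the initial condition. Hoshino \cite{Hos} treated $\gamma=2$ with rougher noise and found the threshold $\alpha=-1/4$. Hairer \cite{Hai24} described a limit beyond it in which the noise is weakened as the mollification is removed. Sauer and Steele \cite{SS}, following \cite{ES}, recently proved global existence for the generalised KPZ equation in the full subcritical regime. Their result includes global existence for \eqref{eq:sbe} when $\gamma=2$ and $\alpha>-1/4$. It rests on a supremum bound for the height, which is scaling critical for $\gamma=2$ but supercritical for $\gamma<2$.

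For $\gamma<2$ the closest work is \cite{Ji}. There a nine-component enhancement and a Zvonkin transform lead to $L^1$, energy and Besov bounds for a remainder, in terms of $\norm{u_0}_{L^2}$, when
\begin{equation}\label{eq:ji}
 \alpha>\max\Bigl\{\frac{7-4\gamma}2,\frac{15-8\gamma}6\Bigr\},
\end{equation}
and to compactness of the mollified solutions. Local solutions for $\alpha=1/2$ and $\gamma>3/2$ are built in \cite{ZLY}, and the flow approach \cite{Duch} gives local theories for a class of subcritical equations with fractional dissipation. On the line $\alpha=1-\gamma/2$, where white noise is invariant, there is a theory of energy solutions \cite{GJ,GP20,GPP}.

Several of our tools come from earlier work. Division by a Jacobian is taken from the Zvonkin transforms of \cite{ZZZ,Ji}, although we do not change coordinates. The commutator estimate is of the kind used in paracontrolled calculus \cite{GIP}. That singular objects can be bounded through their more regular derivative with respect to the noise is the idea of the spectral gap method \cite{LOTT,HS,BH}. We apply it to a functional of the exact solution, using the inequality of Maurey and Pisier \cite{Pis}. A related bootstrap, based on Gaussian isoperimetry, is used for planar growth equations in \cite{Univ}. Frequency splittings adapted to the size of the solution appear in \cite{GH,HR}. The one-sided estimate is Oleinik's \cite{Ole}, and the logarithmic loss it incurs under bounded forcing has a counterpart in \cite{KKS}.

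\subsection{Outline and Main Result}
Notation and classical facts are gathered in Appendix~\ref{app:notation}. The argument has three steps.

\smallskip\noindent\emph{Step 1: ratio transform.}
On a short time window write $u=U+V$, where $U$ is the full nonlinear solution started from zero. With $b=2U$,
\begin{equation}\label{eq:V}
 \Lg V=\partial_x(bV+V^2).
\end{equation}
Let $J$ solve the linear part of \eqref{eq:V} with $J(0)=1$, and put $\zeta=bJ$. In the equation for $m=V/J$, the drift appears only through a commutator with $\zeta$. This commutator is small whenever $\zeta$ is small in the space--time H\"older space $\Cc^{\beta-\delta}$, however close $\beta>0$ is to zero.

\smallskip\noindent\emph{Step 2: linear response.}
The derivative of $\zeta$ with respect to the noise is an explicit function of $\zeta$ itself, and $\zeta$ is centred by symmetry. A Gaussian inequality then shows that $\zeta$ is small with overwhelming probability. This is where $q>\max\{0,-\alpha\}$ is used.

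\smallskip\noindent\emph{Step 3: deterministic closure.}
If $|V|\lesssim M$, a primitive of $V$ solves, up to a small correction, a Hamilton--Jacobi equation with forcing of size $M^{2-2c_1}$ for some $c_1>0$. Oleinik's estimate, applied at every scale, then improves the bound on $V$ to $|\bar u_0|+1/t+CM^{1-c_1}\log M$.

\smallskip
The resulting range is $q>\max\{0,-\alpha\}$, that is,
\begin{equation}\label{eq:range}
 1<\gamma\le2,\qquad \alpha>\max\Bigl\{\frac{5-3\gamma}2,\frac{5-3\gamma}4\Bigr\}.
\end{equation}
In this range we can fix
\begin{equation}\label{eq:beta}
 \max\{0,-\alpha\}<\beta<\min\{q,\delta\}.
\end{equation}

\begin{theorem}[A priori estimate and global solution]\label{thm:main}
Assume \eqref{eq:range} and \eqref{eq:beta}. There are $C,\theta>0$, depending only on $\alpha,\gamma,\beta,\phi$, such that the following holds.
\begin{enumerate}[label=(\roman*),leftmargin=*]
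\item For each $\eps\in(0,1]$ and integer $j\ge0$ there is a random variable $\Mf\ge1$ with $\E\exp(\Mf^\theta)\le C$ such that, almost surely, for all $u_0\in\Xc$, $t\in(j,j+1]$ and $r\in[1,\infty]$,
\begin{align}
 \norm{\Phi^\eps_{0,t}u_0-U^\eps(t)}_{L^r}&\le\Mf+C\min\bigl\{\norm{u_0}_{L^r},\,|\bar u_0|+t^{-1}\bigr\},\label{eq:main1}\\
 \norm{\Phi^\eps_{0,t}u_0-U^\eps(t)}_{C^\beta}&\le\bigl(\Mf+C|\bar u_0|+Ct^{-1}\bigr)^2,\label{eq:main2}\\
 \norm{U^\eps(t)-X^\eps(t)}_{C^{2\beta-\delta}}&\le\Mf^2.\label{eq:main3}
\end{align}
\item There is a flow $\Phi$ on $\Xc$, independent of $\phi$, which also satisfies (i), and for all $u_0\in\Xc$ and $k,T_*<\infty$,
\[
 \Phi^\eps_{0,\cdot}u_0\longrightarrow\Phi_{0,\cdot}u_0\quad\text{in }L^k(\Omega;C([0,T_*];\Xc)).
\]
Moreover $\Phi^\eps_{0,\cdot}u_0-X^\eps$ converges in $L^k(\Omega;C([t_0,T_*];C^s))$ for $t_0>0$ and $s<2\beta-\delta$.
\end{enumerate}
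\end{theorem}

\begin{proof}
Proposition~\ref{prop:enh} shows that the enhancement of a short window is small with high probability. On such a window, Propositions~\ref{prop:apriori} and~\ref{prop:stab} give pathwise bounds and stability. The windows are joined in Proposition~\ref{prop:global}, which is (i), and in Proposition~\ref{prop:conv}, which is (ii).
\end{proof}

The range \eqref{eq:range} is strictly larger than \eqref{eq:ji} for every $\gamma$. For instance, at $\alpha=0$ the condition $\gamma>15/8$ becomes $\gamma>5/3$, and on the line $\alpha=1-\gamma/2$ the condition $\gamma>9/5$ becomes $\gamma>3/2$. Our remainder differs from that of \cite{Ji}, and it is measured in Lebesgue and H\"older norms; we do not claim an $L^2_tH^{\gamma/2}$ bound for it. No further enlargement of the range is possible.

\begin{theorem}[Optimality]\label{thm:sharp}
Let $1<\gamma\le2$, and let $\eps\to0$ along any sequence.
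\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $q\le0$, $t>0$ and $s>q-\delta$, then
\[
 \norm{U^\eps(t)-X^\eps(t)}_{C^s}\quad\text{and}\quad
 \sup_{a\ge1}a^{-1}\norm{\Phi^\eps_{0,t}a-U^\eps(t)}_{L^2}
\]
are not both bounded in probability; here $a$ is a constant initial datum. In particular, \eqref{eq:main1} and \eqref{eq:main3} cannot both hold for any $\beta>0$.
\item If $0<q\le-\alpha$, there is $u_0\in C^\infty(\T)$ such that $(U^\eps,\Phi^\eps_{0,\cdot}u_0)$ is not tight in $C([0,T];\Xc)^2$ for any $T>0$.
\end{enumerate}
\end{theorem}

This is proved in Section~\ref{sec:sharp}. For $q\le0$ it does not exclude limits that violate the estimates of Theorem~\ref{thm:main}.

\section{Enhanced equation and ratio transform}\label{sec:enh}

Except in Section~\ref{sec:sharp}, we assume \eqref{eq:range} and \eqref{eq:beta}. Choose $\alpha_0$, and then $\mu$, with
\begin{equation}\label{eq:exponents}
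\begin{gathered}
 -\beta<\alpha_0<\alpha,\qquad \beta<q_0:=\alpha_0+\tfrac{3\gamma-5}2<\delta,\\
 \max\{\beta,\delta-\beta\}<\mu<\min\{\delta,\delta+\alpha_0\}.
\end{gathered}
\end{equation}
The first choice is possible by \eqref{eq:beta}, and the second because $q_0<\delta+\alpha_0$. Note that $\alpha_0<1$ and $\mu<\gamma/2\le1$.

\subsection{Burgers enhancement}

We work on a window $[0,T]$, $T\le1$, viewed inside the compact group $\G:=(\R/4\mathbb Z)\times\T$, and write $\one_T$ for the indicator of $[0,T]\times\T$. Let $\mathsf p_t$ be the kernel of $e^{-t\Lambda^\gamma}$, and let $\omega$ be smooth, with $\omega=1$ on $[0,1]$ and $\omega=0$ on $[2,\infty)$. Denote by $\Ic$ the convolution on $\G$ with $P(t,x):=\omega(t)\mathsf p_t(x)$, $0<t<4$, and set $\Kc:=\partial_x\Ic$. If $g$ is supported in times $[0,1]$, then $\Ic g$ is its Duhamel integral on $[0,1]$.

Let $b$ be bounded and supported in the window. Since $\norm{\partial_x\mathsf p_t}_{L^1}\lesssim t^{-1/\gamma}$ is integrable,
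\begin{equation}\label{eq:volterra}
 V=g+\Kc(bV)
\end{equation}
is a Volterra equation. It is uniquely solvable in $L^p(\G)$ and in $C(\G)$, and for $t\le1$ the solution on $[0,t]$ depends only on $g$ on $[0,t]$.

Let $E$ be the closure of $C^\infty(\G)$ in the norm $\norm f_{\Cc^\mu}+\sum_{i\le4}\norm{\partial_x^if}_\infty$. For $f\in E$ define
\begin{equation}\label{eq:enh}
\begin{gathered}
 U=f+\Kc(\one_TU^2),\qquad b=2\,\one_TU,\qquad J=1+\Kc(bJ),\\
 \zeta=bJ,\qquad H=\Pi\Ic(\one_TU^2),
\end{gathered}
\end{equation}
where $\Pi$ removes the spatial mean at each time. The function $U$ exists by Lemma~\ref{lem:classical}. The \emph{enhancement} of $f$ is $Z(f):=(\zeta,H)$, with the norms
\[
 \norm\zeta:=\norm\zeta_{\Cc^{\beta-\delta}},\qquad \norm Z:=\norm\zeta+\norm H_{\Cc^{2\beta+2-\gamma}}.
\]
By the implicit function theorem and the solvability of \eqref{eq:volterra}, the map $f\mapsto(U,J)\in C(\G)^2$ is continuously differentiable. Hence so is $f\mapsto Z(f)$, even with values in $L^\infty\times\Cc^\gamma$.

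The random input is $f=\Ic(\one_T\Lambda^{1-\alpha}\rho(D)\xi)$, where $\rho(D)$ is the spatial multiplier $\rho(n)=\widehat\phi(\eps n)$. This field is smooth in $x$ and H\"older continuous in $t$ of every order below $1/2$, so it belongs to $E$. On the window, $f=X^\eps$ and $U=U^\eps=X^\eps+\partial_xH$.

\subsection{Ratio transform and linear response}

For bounded $\zeta$ set $\Com_\zeta m:=\Kc(m\zeta)-m\Kc\zeta$.

\begin{lemma}[Commutator estimate]\label{lem:com}
Uniformly in $p\in[1,\infty]$,
$\norm{\Com_\zeta m}_{B^\mu_p}\lesssim\norm\zeta\,\norm m_{B^\mu_p}$.
\end{lemma}

\begin{proof}
We decompose
\[
 \Com_\zeta m=\bigl[\Kc(m\prec\zeta)-m\prec\Kc\zeta\bigr]+\Kc(m\succeq\zeta)-m\succeq\Kc\zeta .
\]
The last two terms obey the bound by \eqref{eq:bony2} and Lemma~\ref{lem:kernel}, since $\norm{\Kc\zeta}_\infty\lesssim\norm{\Kc\zeta}_{\Cc^\beta}\lesssim\norm\zeta$. With $m_j=S_{j-j_0}m$, the bracket is the sum over $j$ of
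\[
 \int_\G K_j(z')\,[m_j(z-z')-m_j(z)]\,\Delta_j\zeta(z-z')\dd z',
\]
where $K_j$ is a sum of boundedly many blocks $\Delta_i\partial_xP$ with $|i-j|\lesssim1$. This term has spectrum in an annulus of scale $2^j$. By \eqref{eq:diff} and Lemma~\ref{lem:kernel}, its $L^p$ norm is at most a constant times $2^{-j(\delta+\mu)}2^{j(\delta-\beta)}\norm m_{B^\mu_p}\norm\zeta$. Summation in $j$ finishes the proof.
\end{proof}

Fix $\eta_0\in(0,1/2]$ so small that $\norm\zeta\le\eta_0$ implies $\norm{\Kc\zeta}_\infty\le1/2$, and that $\Com_\zeta$ has norm at most $1/2$ on every $B^\mu_p$. For such $\zeta$, the operator
\[
 \Rc_\zeta:=(1-\Com_\zeta)^{-1}
\]
has norm at most $2$ on $B^\mu_p$, and by the resolvent identity it is Lipschitz in $\zeta$ in operator norm.

\begin{proposition}[Ratio transform]\label{prop:ratio}
Let $b,J,\zeta$ be as in \eqref{eq:enh}, with $\norm\zeta\le\eta_0$. Then $\frac12\le J\le\frac32$ and $\norm J_{\Cc^\beta}\lesssim1$. For $g\in B^\mu_p$, the solution of \eqref{eq:volterra} is $V=J\,\Rc_\zeta g$.
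\end{proposition}

\begin{proof}
The bounds follow from $J=1+\Kc\zeta$. If $m=\Rc_\zeta g$, then
\[
 Jm=m+m\Kc\zeta=g+\Kc(m\zeta)=g+\Kc(b\,Jm),
\]
and \eqref{eq:volterra} has only one solution.
\end{proof}

We next differentiate the enhancement. With $d=\gamma+1$, define
\[
 \kappa:=\frac{q_0-\beta}2,\qquad \frac d{p_0}:=\mu+\delta-q_0,\qquad \frac d{p_1}:=\delta-\beta-\kappa .
\]
Since $\alpha_0+\delta-d/2=q_0-\delta$ and $\mu<\alpha_0+\delta$, we have $p_0>2$, and \eqref{eq:embed} gives
\begin{equation}\label{eq:chain}
 B_2^{\alpha_0+\delta}\subset B^\mu_{p_0}\subset\Cc^{q_0-\delta}\cap L^{p_1},\qquad
 L^{p_1}\subset\Cc^{\beta-\delta+\kappa},\qquad B^\mu_{p_1}\subset\Cc^\kappa .
\end{equation}

\begin{proposition}[Linear response]\label{prop:response}
For bounded $\zeta$ with $\norm\zeta\le\eta_0$, put $J=1+\Kc\zeta$ and define $\Tc_\zeta g:=(\mathsf a,\mathsf j,\mathsf h)$ by
\[
 m=\Rc_\zeta g,\quad \mathsf j=\Rc_\zeta\Kc(2\,\one_TJ^2m),\quad
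 \mathsf a=2\,\one_TJ^2m+\mathsf j\succeq\zeta,\quad \mathsf h=\Pi\Ic(m\zeta).
\]
Then
\[
 \Tc_\zeta:B^\mu_{p_0}\to\Cc^{\beta-\delta+\kappa}\times\Cc^\kappa\times\Cc^{2\beta+2-\gamma+\kappa}
\]
is bounded and is Lipschitz in $\zeta$ in operator norm, uniformly in $T$. If $Z(f)=(\zeta,H)$ with $\norm\zeta\le\eta_0$, then
\begin{equation}\label{eq:DZ}
 DZ(f)g=(\mathsf a+\mathsf j\prec\zeta,\ \mathsf h),\qquad g\in E.
\end{equation}
\end{proposition}

\begin{proof}
We have $m\in B^\mu_{p_0}$, so $\one_TJ^2m\in L^{p_1}$ by \eqref{eq:chain}. As $\Kc L^{p_1}\subset B^\delta_{p_1}\subset B^\mu_{p_1}$, it follows that $\mathsf j\in B^\mu_{p_1}\subset\Cc^\kappa$. By \eqref{eq:bony2}, $\mathsf j\succeq\zeta\in B^{\mu+\beta-\delta}_{p_1}\subset L^{p_1}$, whence $\mathsf a\in L^{p_1}$. Next, $m\prec\zeta\in\Cc^{q_0+\beta-2\delta}$ by \eqref{eq:bony1}, and $m\succeq\zeta\in B_{p_0}^{\mu+\beta-\delta}$, which embeds in the same space. Therefore $\mathsf h\in\Cc^{q_0+\beta+2-\gamma}$. Every operation used is a bounded multilinear map or an application of $\Rc_\zeta$, which gives the Lipschitz dependence.

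Denote derivatives in the direction $g$ by a dot. Differentiating \eqref{eq:enh},
\[
 \dot U=g+\Kc(b\dot U),\qquad \dot J=\Kc(2\,\one_TJ\dot U)+\Kc(b\dot J).
\]
Proposition~\ref{prop:ratio} gives $\dot U=Jm$ and $\dot J=J\mathsf j$. Thus $\dot\zeta=2\,\one_TJ^2m+\mathsf j\zeta$ and $\dot H=\Pi\Ic(b\dot U)=\mathsf h$.
\end{proof}

Formula \eqref{eq:DZ} expresses $DZ$ through $Z$ alone. In Appendix~\ref{app:stoch} we deduce from it the only stochastic estimate that we need for the enhancement.

\begin{proposition}[Bounds for the enhancement]\label{prop:enh}
There are $T_0\le1$, $\theta\in(0,\frac12)$ and $c,C>0$ such that, for $T\le T_0$ and every $\eps>0$, the enhancement of the random input satisfies
\begin{equation}\label{eq:tail}
 \Pp(\norm Z>\eta_0/2)\le Ce^{-cT^{-2\theta}}.
\end{equation}
Let $Z_1,Z_2$ come from two mollifications $\rho_1,\rho_2$ of the same noise, and set $[\rho]:=\sup_{n\ne0}|n|^{-\theta}|\rho(n)|$. Then
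\begin{equation}\label{eq:cauchy}
 \E\bigl[\one_{\{\norm{Z_1},\norm{Z_2}\le\eta_0\}}\norm{Z_1-Z_2}\bigr]\le C[\rho_1-\rho_2]+Ce^{-cT^{-2\theta}}.
\end{equation}
\end{proposition}

\section{A priori estimates}\label{sec:apriori}

\subsection{Multiscale Oleinik estimate}

We let $\Lambda^\gamma$ annihilate affine functions.

\begin{lemma}\label{lem:HJ}
Let $w\in C([t_1,t_2];C^1)$ satisfy $w(t,x+1)=w(t,x)+\bar u$ and
\[
 \Lg w=w_x^2+F,\qquad |F|\le A^2,
\]
where $A>0$. Put $L=t_2-t_1$. Then for all $x$, all integers $n\ge0$ and $y=2^{-n}$,
\[
 \frac{|w(t_2,x+y)-w(t_2,x)|}y\le\min\Bigl\{\norm{w_x(t_1)}_\infty,\ |\bar u|+\frac1{2L}\Bigr\}+(3n+2)A .
\]
\end{lemma}

\begin{proof}
For $0<s\le L$, solve the equation with $F=0$ from the datum $w(t_2-s)$, and let $w^s$ be the value of the solution at time $t_2$. The maximum principle gives $\norm{w(t_2)-w^s}_\infty\le A^2s$. The second derivative $\mathsf w$ of an unforced solution satisfies $\Lg\mathsf w=2\mathsf w^2+c\,\mathsf w_x$ for a function $c$, so $w^s_{xx}\ge-1/(2s)$. This bound, periodicity, and the maximum principle for the first derivative show that $\norm{w^L_x}_\infty$ is at most the minimum in the statement.

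Let $D_y:=(w(t_2,x+y)-w(t_2,x))/y$ for $y>0$. Then
\[
 D_{2y}-D_y=\frac{w(t_2,x+2y)-2w(t_2,x+y)+w(t_2,x)}{2y}\ge-\frac y{4s}-\frac{2A^2s}y .
\]
If $y\le AL$, the choice $s=y/A$ gives $D_y\le D_{2y}+3A$. Starting from $y=2^{-n}$, double $y$ until $y=1$ or $y>AL$; this takes at most $n$ steps. In the first case $D_y=\bar u\le\norm{w_x^L}_\infty$. In the second, $D_y\le\norm{w^L_x}_\infty+2A^2L/y\le\norm{w^L_x}_\infty+2A$. This proves the upper bound for $D_{2^{-n}}$. The lower bound follows by considering $w(t,-x)$.
\end{proof}

\subsection{Pathwise estimates and closure}

In this subsection $f\in E$ is smooth in $x$, its enhancement satisfies $\norm Z\le\eta_0$, and $V$ solves \eqref{eq:V} on $[0,T]$ with $V(0)=u_0\in C^\infty(\T)$. Constants do not depend on $f$, $T$ or $u_0$. Put
\[
 c_1:=\tfrac12\bigl(1-(\delta-\beta)/\mu\bigr),\qquad\text{so that}\qquad 0<2c_1\le\beta/\mu .
\]

\begin{lemma}[Improvement of the supremum]\label{lem:core}
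Let $M\ge2$ and $0\le t_1<t_2\le T$. Suppose that $|V|\le4M$ and $V=Jm$ on $[t_1,t_2]$, where $\norm m_{\Cc^\mu}\lesssim M^2$. Then $\norm{V(t_2)}_{C^\beta}\lesssim M^2$ and
\[
 \norm{V(t_2)}_\infty\le\min\Bigl\{\norm{V(t_1)}_\infty,\ |\bar u_0|+\frac1{2(t_2-t_1)}\Bigr\}+CM^{1-c_1}\log M .
\]
\end{lemma}

\begin{proof}
The H\"older bound holds because $\mu>\beta$. Truncating $m$ at $\pm8M$ changes nothing on $[t_1,t_2]$ and does not increase H\"older seminorms, so we may assume $|m|\le8M$ on $\G$. Choose $n$ with $2^{n\mu}\asymp M$ and split $m\zeta=G_1+G_2$, where
\[
 G_1:=\sum_{j>n}S_{j-j_0}m\,\Delta_j\zeta .
\]
The term $G_2$ consists of the remaining summands of $m\prec\zeta$ and of $m\succeq\zeta$. Since $0<\delta-\beta<\mu$,
\[
 \norm{G_2}_\infty\lesssim M2^{n(\delta-\beta)}+\sum_i\min\{M,M^22^{-i\mu}\}2^{i(\delta-\beta)}\lesssim M2^{n(\delta-\beta)}\lesssim M^{2-2c_1}.
\]
Let $z:=\Ic G_1$. By Lemma~\ref{lem:kernel}, $\norm{z_x}_\infty\lesssim M2^{-n\beta}\lesssim M^{1-2c_1}$. Also $\Lg z=G_1+G_3$, where $G_3$ is the convolution of $G_1$ with the smooth kernel $\omega'(t)\mathsf p_t(x)$. Thus $\norm{G_3}_\infty\lesssim\norm{G_1}_{\Cc^{\beta-\delta}}\lesssim M$.

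Let $v$ be a spatial primitive of $V$, with additive constants chosen so that $\Lg v=bV+V^2$. On $[t_1,t_2]$ we have $bV=m\zeta$. Hence $w:=v-z$ solves
\[
 \Lg w=w_x^2+F,\qquad F:=2Vz_x-z_x^2+G_2-G_3,\qquad |F|\lesssim M^{2-2c_1}.
\]
Apply Lemma~\ref{lem:HJ} with $A\asymp M^{1-c_1}$ and a dyadic $y\asymp M^{-2/\beta}$, and use $V=w_x+z_x$. This bounds the average of $V(t_2)$ over any interval of length $y$ by the right-hand side of the claim. That average differs from the values of $V(t_2)$ on the interval by $O(M^2y^\beta)=O(1)$.
\end{proof}

\begin{proposition}[Pathwise a priori bounds]\label{prop:apriori}
For $0<t\le T$ and $1\le r\le\infty$,
\begin{gather}
 \norm{V(t)}_\infty\lesssim|\bar u_0|+t^{-1},\qquad \norm{V(t)}_{C^\beta}\lesssim(|\bar u_0|+t^{-1})^2,\label{eq:cdfi}\\
 \norm{V(t)}_{L^r}\le C_0(1+\norm{u_0}_{L^r}).\label{eq:Lr}
\end{gather}
\end{proposition}

\begin{proof}
Let $W(t):=|\bar u_0|+t^{-1}\ge1$, and let $Q$ be the maximum over $(0,T]$ of $\norm{V(t)}_\infty/W(t)$. Fix $t_2\in(0,T]$ and put $M:=\max\{Q,2\}W(t_2)$. Then $|V|\le4M$ on $[t_2/4,t_2]$. Take a smooth $\vartheta(t)\in[0,1]$ that vanishes for $t\le t_2/4$, equals one for $t\ge t_2/2$, and has $|\vartheta'|\lesssim1/t_2\le M$. On $[0,t_2]$, the function $\vartheta V$ solves \eqref{eq:volterra} with
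\[
 g=\Kc(\one_{t_2}\vartheta V^2)+\Ic(\one_{t_2}\vartheta'V),\qquad \norm g_{\Cc^\mu}\lesssim M^2 .
\]
By Proposition~\ref{prop:ratio}, $V=J\Rc_\zeta g$ on $[t_2/2,t_2]$. Lemma~\ref{lem:core} gives $\norm{V(t_2)}_{C^\beta}\lesssim M^2$ and
\[
 \norm{V(t_2)}_\infty\le W(t_2)+CM^{1-c_1}\log M .
\]
If $Q\ge2$, choose $t_2$ where the maximum is attained. The left-hand side is then $M$, so $M\le2W(t_2)+C$ and $Q\lesssim1$. This proves \eqref{eq:cdfi}.

For \eqref{eq:Lr}, note that $V$ solves \eqref{eq:volterra} on $[0,T]$ with
\begin{equation}\label{eq:g}
 g=e^{-|t|\Lambda^\gamma}u_0+\Kc(\one_TV^2),\qquad \norm g_{\Cc^\mu}\lesssim\norm{u_0}_{C^\mu}+\norm{\one_TV}_\infty^2 ,
\end{equation}
where $|t|$ is the distance to $0$ in $\R/4\mathbb Z$. Let $V^a$ be the solution with constant datum $a$, and let $M$ be the supremum of $|V^a|$ on the window. If $M>\max\{2,|a|\}$, Lemma~\ref{lem:core} with $t_1=0$ gives $M\le|a|+CM^{1-c_1}\log M$. Hence $|V^a|\le C_0(1+|a|)$ for some $C_0\ge1$.

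Now apply Lemma~\ref{lem:classical}(ii) to $V-V^a$ and to $V^{-a}-V$. For $a\ge0$ this yields
\[
 \int_\T\bigl(|V(t)|-C_0-C_0a\bigr)_+\dd x\le\int_\T(|u_0|-a)_+\dd x .
\]
For $1<r<\infty$, multiply by $a^{r-2}$ and integrate over $a>0$ to get $\norm{(|V(t)|/C_0-1)_+}_{L^r}\le\norm{u_0}_{L^r}$. This gives \eqref{eq:Lr}, and the cases $r=1,\infty$ follow as limits.
\end{proof}

\begin{proposition}[Stability]\label{prop:stab}
For $i=1,2$, let $f_i\in E$ be smooth in $x$ with $\norm{Z(f_i)}\le\eta_0$, and let $u_i=U_i+V_i$, where $V_i(0)=u_0\in C^\infty$. If $\norm{u_0}_{C^{\beta-\delta}}\le M$ and $M\ge1$, then for $t\le T$,
\[
 \norm{u_1(t)-u_2(t)}_\Xc\le\norm{f_1(t)-f_2(t)}_\Xc+CM^4\norm{Z(f_1)-Z(f_2)}^{\beta/9}.
\]
\end{proposition}

\begin{proof}
Put $\eta:=\norm{Z(f_1)-Z(f_2)}\le1$. Since $U_i=f_i+\partial_xH_i$, it suffices to estimate $V_1-V_2$.

Assume first that $\norm{u_0}_{C^\mu}\le M_1$ with $M_1\ge1$. Then $|V_i|\lesssim M_1$ by \eqref{eq:Lr}. Let $g$ be given by \eqref{eq:g} with $V=V_2$, so that $V_2=J_2\Rc_{\zeta_2}g$ on the window, and set $\tilde V:=J_1\Rc_{\zeta_1}g$. Then $|\tilde V|\lesssim M_1^2$ and $|\tilde V-V_2|\lesssim\eta M_1^2$. Moreover $\Lg\tilde V=\partial_x(b_1\tilde V+V_2^2)$ with $\tilde V(0)=u_0$. So $V_1-\tilde V=e_x$, where $e$ is periodic and
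\[
 \Lg e=(b_1+V_1+\tilde V)e_x+\tilde V^2-V_2^2,\qquad e(0)=0 .
\]
The maximum principle gives $|e|\lesssim\eta M_1^4$, and hence $\norm{V_1(t)-V_2(t)}_\Xc\lesssim\eta M_1^4$.

In general, replace $u_0$ by its smooth frequency truncation at $|n|\sim1/\ell$, with $\ell\le1$. This moves $u_0$ by $O(M\ell^{1+\beta-\delta})=O(M\ell^\beta)$ in $\Xc$. By Lemma~\ref{lem:classical}(iv) it moves each $V_i(t)$ by no more. The new datum has $M_1\lesssim M\ell^{-2}$. Thus $\norm{V_1(t)-V_2(t)}_\Xc\lesssim M\ell^\beta+\eta M^4\ell^{-8}$, and we take $\ell=\eta^{1/9}$.
\end{proof}

\subsection{Canonical approximation and global consequences}

The enhancement of a window $[s,s+T]$ is defined from the noise shifted in time by $s$, so its law does not depend on $s$. On that window, the zero-datum solution is $U_s(t):=\Phi^\eps_{s,t}0$ and the input is $X^\eps(t)-e^{-(t-s)\Lambda^\gamma}X^\eps(s)$.

\begin{proposition}[Uniform bounds]\label{prop:global}
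Part (i) of Theorem~\ref{thm:main} holds.
\end{proposition}

\begin{proof}
By approximation we may take $u_0$ smooth. We drop $\eps$ from the notation and write $u(t)=\Phi_{0,t}u_0$. Call a dyadic $\tau\le T_0/2$ good if $\norm Z\le\eta_0$ for every window $[s,s+2\tau]$ with $s\in\tau\mathbb Z$ and $(j-1)_+\le s\le j+1$. By \eqref{eq:tail}, $\tau$ fails to be good with probability at most $C\tau^{-1}e^{-c(2\tau)^{-2\theta}}$. Let $\tau$ be the largest good value, and set
\[
 \Mf:=C\Bigl(\tau^{-1}+\sup_{(j-1)_+\le s\le j+1}\norm{X(s)}_{C^{\beta-\delta}}\Bigr).
\]
Together with \eqref{eq:X}, this gives $\E\exp(\Mf^\theta)\le C$.

If $t<\tau$, then $j=0$, and the three estimates follow from Proposition~\ref{prop:apriori} and $U-X=\partial_xH$ on the window $[0,2\tau]$. If $t\ge\tau$, choose one of the windows above with $\tau\le t-s<2\tau$. Both $u-U_s$ and $U-U_s$ solve \eqref{eq:V} there, with means $\bar u_0$ and $0$. So \eqref{eq:cdfi} gives
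\[
 \norm{u(t)-U(t)}_\infty\lesssim|\bar u_0|+\tau^{-1},\qquad \norm{u(t)-U(t)}_{C^\beta}\lesssim(|\bar u_0|+\tau^{-1})^2 .
\]
As $|\bar u_0|\le\norm{u_0}_{L^r}$, this proves \eqref{eq:main1} and \eqref{eq:main2}. Finally,
\[
 U(t)-X(t)=(U-U_s)(t)+\partial_xH(t-s)-e^{-(t-s)\Lambda^\gamma}X(s),
\]
and the $C^{2\beta-\delta}$ norms of these terms are $O(\tau^{-2})$, $O(1)$ and $O(\tau^{-1}\norm{X(s)}_{C^{\beta-\delta}})$.
\end{proof}

\begin{proposition}[Convergence]\label{prop:conv}
Part (ii) of Theorem~\ref{thm:main} holds.
\end{proposition}

\begin{proof}
The maps $\Phi^\eps_{s,t}$ are uniformly Lipschitz on $\Xc$, so we may take $u_0$ smooth. Let $\Phi^1,\Phi^2$ be the flows for two mollifications at scales $\eps_1,\eps_2$, possibly with different $\phi$, and put $u_i(t)=\Phi^i_{0,t}u_0$. Fix $M\ge1$ and $T\le T_0$, and cover $[0,T_*]$ by the windows starting at $t_l=lT\le T_*$. Since $\Phi^1$ does not expand distances between data of equal mean, telescoping gives
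\[
 \sup_{t\le T_*}\norm{u_1(t)-u_2(t)}_\Xc\le\sum_l\ \sup_{t_l\le t\le t_l+T}\norm{\Phi^1_{t_l,t}u_2(t_l)-\Phi^2_{t_l,t}u_2(t_l)}_\Xc .
\]
Suppose that all enhancements $Z_{i,l}$ of these windows have norm at most $\eta_0$, and that $\norm{u_2(t)}_{C^{\beta-\delta}}\le M$ for $t\le T_*$. By Proposition~\ref{prop:stab}, the $l$th term is then at most
\[
 2\sup_{t\le T_*+1}\norm{X_1(t)-X_2(t)}_\Xc+CM^4\norm{Z_{1,l}-Z_{2,l}}^{\beta/9}.
\]
As $\eps_1,\eps_2\to0$, the first term tends to zero in probability and $[\rho_1-\rho_2]\to0$. Proposition~\ref{prop:enh} and the inequalities of Jensen and Markov give, for $a\in(0,1)$,
\begin{multline*}
 \limsup_{\eps_1,\eps_2\to0}\Pp\Bigl(\sup_{t\le T_*}\norm{u_1(t)-u_2(t)}_\Xc>a\Bigr)\\
 \le\sup_{\eps_2}\Pp\Bigl(\sup_{t\le T_*}\norm{u_2(t)}_{C^{\beta-\delta}}>M\Bigr)+C_{T_*}\frac{M^4}{aT}e^{-c'T^{-2\theta}}.
\end{multline*}
Let $T\to0$ and then $M\to\infty$. The right-hand side tends to zero by \eqref{eq:main1} with $r=\infty$, \eqref{eq:main3} and \eqref{eq:X}. So the solutions converge in probability, and the limit does not depend on $\phi$. The bounds in (i) give uniform integrability, and interpolation with them gives the convergence in $C^s$.

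Along a subsequence $\eps_n$, the convergence is almost sure for a countable dense set of data, hence for all $u_0\in\Xc$ by equicontinuity. This defines $\Phi_{0,t}$. It satisfies (i) with $\Mf$ replaced by its lower limit along $\eps_n$, whose moment is bounded by Fatou's lemma. The same construction applies from any initial time. By equicontinuity again, $\Phi_{t,t'}\Phi_{s,t}=\Phi_{s,t'}$ almost surely for $s\le t\le t'$.
\end{proof}

\begin{corollary}[Synchronization]
Assume \eqref{eq:range} and $\gamma<2$. There is $\lambda>0$ such that, for $a\in\R$ and $t\ge1$,
\[
 \sup_{\bar u_0=\bar u_0'=a}\norm{\Phi_{0,t}u_0-\Phi_{0,t}u_0'}_\Xc\le C(\Mf+|a|)e^{-\lambda t},
\]
with $\Mf$ as in Theorem~\ref{thm:main} for $j=0$. For each $a$ there is exactly one invariant probability measure on $\{u\in\Xc:\bar u=a\}$.
\end{corollary}

\begin{proof}
The periodic jump kernel of $\Lambda^\gamma$ is bounded below by some $\lambda>0$. Hence $\Lambda^\gamma e\ge\lambda(\max e-\bar e)$ at a maximum point of $e$, and symmetrically at a minimum point. In the proof of Lemma~\ref{lem:classical}(iv), $\osc e$ therefore decays at rate $\lambda$. Thus $\Phi^\eps_{s,t}$, and so $\Phi_{s,t}$, contracts data of equal mean by the factor $e^{-\lambda(t-s)}$. Combining this with \eqref{eq:main1} at $t=1$ gives the estimate. The contraction also shows that $\Phi_{-s,0}a$ is Cauchy in $L^1(\Omega;\Xc)$ as $s\to\infty$. The law of its limit is invariant and attracts every initial law on data of mean $a$.
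\end{proof}

\section{Optimality of the range}\label{sec:sharp}

\subsection{Critical and supercritical forcing}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(i)]
We may assume $q-\delta<s<0$. Let $X^a$ solve
\[
 (\partial_t+\Lambda^\gamma-2a\partial_x)X^a=\Lambda^{1-\alpha}\xi^\eps,\qquad X^a(0)=0,
\]
and put $Y^a(t):=\Phi^\eps_{0,t}a-a-X^a(t)$. The shear $x\mapsto x-2at$ preserves the law of $\xi^\eps$ and maps the solution with datum $a$ to $a$ plus a solution with datum zero. Hence $\norm{Y^a(t)}_{C^s}$ has the same law as $\norm{U^\eps(t)-X^\eps(t)}_{C^s}$.

Fix $L\ge2$, let $N$ be large, and set $a=N^\delta$. Let $\mathsf P$ project onto the modes $N\le|n|\le LN$, and let $G:=\mathsf P(X^a-X^0)(t)$. For small $\eps$,
\begin{align*}
 \E\norm G_{L^2}^2&\gtrsim\sum_{N\le n\le LN}n^{2-2\alpha}\int_0^te^{-2\tau(2\pi n)^\gamma}|e^{4\pi ian\tau}-1|^2\dd\tau\\
 &\gtrsim a^2\sum_{N\le n\le LN}n^{-1-2q}\gtrsim N^{2(\delta-q)}\log L .
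\end{align*}
Since $G$ is Gaussian, the Paley--Zygmund inequality gives $\norm G_{L^2}\ge cN^{\delta-q}\sqrt{\log L}$ with probability at least $1/12$.

Suppose that both quantities in the statement are bounded in probability. There is then an $R$, independent of $L$ and $N$, such that with probability greater than $11/12$,
\[
 \norm G_{L^2}\le\norm{\Phi^\eps_{0,t}a-U^\eps(t)}_{L^2}+\norm{\mathsf PY^a(t)}_{L^2}+\norm{\mathsf PY^0(t)}_{L^2}\le R\bigl(N^\delta+(LN)^{-s}\bigr).
\]
Divide by $N^{\delta-q}$ and let $N\to\infty$. We obtain $c\sqrt{\log L}\le R$ for every $L$, which is impossible.
\end{proof}

\subsection{Variance blow-up}

Assume $0<q\le-\alpha$, and put $N:=1/\eps$ and $\nu:=\delta-q$. The assumption means $(\gamma+1)/4\le\nu<\delta$. We will change the noise on part of the circle in a way that barely changes its law, but raises the height by a diverging amount. A barrier shows that this is incompatible with tightness of the slope.

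Fix $T\le1$. Let $\mathcal N$ be the spatial multiplier that vanishes at $n=0$ and satisfies $\partial_x\mathcal N\xi=\Lambda^{1-\alpha}\xi^\eps$. Let $h[\xi]$ solve
\[
 \Lg h=h_x^2+\mathcal N\xi,\qquad h(0)=0,
\]
and set $F(\xi):=\int_\T h[\xi](T,x)\dd x$. Then $\partial_xh[\xi]=U^\eps$. A convex combination of two solutions is a supersolution for the corresponding combination of the noises, so $F$ is convex.

Let $\Sc$ be the operator on $L^2([0,T]\times\T)$ with $X^\eps=\Sc\xi$. On the $n$th spatial mode it acts as $|2\pi n|^{1-\alpha}\widehat\phi(\eps n)$ times the Volterra operator with kernel $e^{-(t-s)|2\pi n|^\gamma}$. Call this restriction $\Sc_n$, and choose $c_0$ with $\widehat\phi\ge\frac12$ on $[-c_0,c_0]$. For large $|n|\le c_0N$, a direct computation gives
\begin{equation}\label{eq:Sn}
 \norm{\Sc_n}_{\rm op}^2\lesssim|n|^{2\nu-1-\gamma},\qquad \norm{\Sc_n^*\Sc_n}_{\rm HS}^2\asymp_T|n|^{4\nu-2-\gamma}.
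\end{equation}

\begin{lemma}[Leading order of the height]\label{lem:height}
Let $0\le D\le1$ be a Hilbert--Schmidt operator that commutes with spatial translations. Uniformly in $D$,
\[
 \E\bigl|F((1-D)\xi)-\norm{\Sc(1-D)}^2_{\rm HS}\bigr|\lesssim N^{2\nu-q/5}.
\]
\end{lemma}

\begin{proof}
The Gaussian field $\tilde X:=\Sc(1-D)\xi$ is stationary in $x$, and $\E|\widehat{\tilde X}(t,n)|^2\lesssim|n|^{2\nu-1}\widehat\phi(\eps n)^2$. Let $Q:=\tilde X^2-\E\tilde X^2$. By Wick's formula and Cauchy--Schwarz, every Fourier coefficient of $Q(t)$ has variance $O(N^{4\nu-1})$. Split $Q=Q^{\rm lo}+Q^{\rm hi}$ smoothly at the spatial frequency $R:=N^{1-q/(2\delta)}$, and let $z$ be the Duhamel integral of $Q^{\rm hi}$. Gaussian hypercontractivity and Sobolev embedding give the following bounds in every $L^k(\Omega)$, for any $\eta>0$ and uniformly in $t$:
\[
 \norm{\tilde X}_\infty\lesssim N^{\nu+\eta},\quad
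 \norm{Q^{\rm lo}}_\infty\lesssim N^{2\nu+\eta}(R/N)^{1/2},\quad
 \norm{z_x}_\infty\lesssim R^{-\delta}N^{2\nu+2\eta}=N^{\nu-q/2+2\eta}.
\]
The function $e:=h[(1-D)\xi]-\partial_x^{-1}\tilde X-z-\int_0^t\E\tilde X^2\dd s$ vanishes at $t=0$ and solves
\[
 \Lg e=(2\tilde X+2z_x+e_x)e_x+2\tilde Xz_x+z_x^2+Q^{\rm lo}.
\]
The maximum principle gives $\E\norm{e(T)}_\infty\lesssim N^{2\nu-q/5}$. Since $\partial_x^{-1}\tilde X$ and $z$ have zero spatial mean, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(ii)]
Let $I=(-\frac18,\frac18)$. Choose a smooth $\varphi\ge0$ on $\T$ with $\varphi(0)=0$ and $\varphi\ge3$ outside $I$, and let $u_0=\varphi'$. Write $h^\varphi$ for the height with noise $\xi$ and datum $\varphi$. Suppose that tightness holds on some time interval. We can then fix $T$ such that, along the sequence, each of the events
\begin{equation}\label{eq:osc}
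 \sup_{t\le T}\osc h[\xi](t)\le1,\qquad \sup_{t\le T}\osc(h^\varphi(t)-\varphi)\le1
\end{equation}
has probability at least $9/10$.

\emph{The perturbation.}
Put $N_-:=N^{1-q/16}$. Let $B$ be a smooth even spatial multiplier with values in $[0,1]$, supported in $N_-\le|n|\le c_0N$, equal to one for $2N_-\le|n|\le c_0N/2$, and with $|B^{(j)}(n)|\lesssim_j|n|^{-j}$. Choose a smooth $\psi_1:\T\to[0,1]$ that vanishes on $[-\frac16,\frac16]$ and satisfies $\psi_2:=\psi_1(\cdot+\frac12)=1-\psi_1$. Set
\[
 A_i:=B\Sc^*\psi_i\Sc B,\qquad A:=A_1+A_2,\qquad \sigma:=\norm A_{\rm HS},\qquad \varpi:=\norm A_{\rm op}.
\]
Then $0\le A_i\le A\le\Sc^*\Sc$. By \eqref{eq:Sn} and $4\nu\ge\gamma+1$,
\[
 \sigma^2\gtrsim\max\{\log N,N^{4\nu-1-\gamma}\},\qquad
 \varpi\lesssim N_-^{2\nu-1-\gamma},\qquad \sigma^2/\varpi\gtrsim N^{2\nu-3q/16}.
\]
Let $\lambda:=\sigma^{-3/2}$ and $\xi_i:=\xi+\lambda A_i\xi$. The relative entropy of the law of $\xi_i$ with respect to that of $\xi$ is $O(\norm{\lambda A_i}_{\rm HS}^2)=O(1/\sigma)$. So the total variation distance between these laws tends to zero.

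\emph{Lower bound.}
We have
\[
 \norm\Sc_{\rm HS}^2-\norm{\Sc(1-A/\varpi)}_{\rm HS}^2
 =\operatorname{Tr}\bigl[\Sc^*\Sc\bigl(1-(1-A/\varpi)^2\bigr)\bigr]\ge\sigma^2/\varpi .
\]
Since $3/16<1/5$, Lemma~\ref{lem:height} gives $F(\xi)-F(\xi-A\xi/\varpi)\ge\sigma^2/(2\varpi)$ with probability tending to one. On this event, convexity yields
\[
 \tfrac12\bigl(F(\xi_1)+F(\xi_2)\bigr)-F(\xi)\ge F\bigl(\xi+\tfrac\lambda2A\xi\bigr)-F(\xi)
 \ge\tfrac{\lambda\varpi}2\bigl(F(\xi)-F(\xi-A\xi/\varpi)\bigr)\ge\tfrac14\sqrt\sigma .
\]
The two differences $F(\xi_i)-F(\xi)$ have the same law, by translation. Therefore
\begin{equation}\label{eq:jump}
 \Pp\bigl(F(\xi_1)-F(\xi)\ge\tfrac14\sqrt\sigma\bigr)\ge\tfrac12-o(1),\qquad \sigma\to\infty .
\end{equation}

\emph{Upper bound.}
We can write $\mathcal NA_1\xi(t)=\int_t^T\mathcal M_{s-t}[\psi_1\Sc B\xi(s)]\dd s$. Here $\mathcal M_\tau$ is a spatial multiplier supported in $N_-\le|n|\le c_0N$, whose $j$th derivative is $O(|n|^{1-2\alpha-j})$ uniformly in $\tau\ge0$. Away from the origin, its kernel is smaller than any power of $1/N$. Since $\psi_1$ vanishes near $\bar I$ and $\E\norm{\Sc B\xi}^2_{L^2}\lesssim N^{2\nu}$, it follows that $\sup_{[0,T]\times I}|\mathcal NA_1\xi|\to0$ in probability.

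Let $e:=h[\xi_1]-h^\varphi$. Then $e(0)\le0$ and
\[
 \Lg e=(h_x[\xi_1]+h^\varphi_x)e_x+\lambda\mathcal NA_1\xi .
\]
By \eqref{eq:osc} and the total variation bound, with probability at least $4/5-o(1)$ we have $\osc(e(t)+\varphi)\le2$ for all $t\le T$. Then $e(t,x)\le e(t,0)-1$ for $x\notin I$, so the maximum of $e(t)$ is always attained in $I$. Evaluating the equation at maximum points gives $\max e(T)\le o(1)$. As $h^\varphi\le h[\xi]+\max\varphi$, we conclude that $F(\xi_1)-F(\xi)\le\max\varphi+1$ with probability at least $4/5-o(1)$. This contradicts \eqref{eq:jump}.
\end{proof}

\appendix

\section{Notation and auxiliary analytic estimates}\label{app:notation}

\paragraph{\bfseries Function spaces.}
We write $C^s=B^s_{\infty,\infty}(\T)$; in Lemma~\ref{lem:HJ} and Lemma~\ref{lem:classical}, integer exponents refer to the classical spaces. On $\G$ we use $|z|=|t|^{1/\gamma}+|x|$, which has homogeneous dimension $d=\gamma+1$. For $j\ge0$, let $S_j$ be the multiplier $\chi_0(2^{-j\gamma}\tau,2^{-j}n)$, where $\chi_0\in C_c^\infty(\R^2)$ is even in each variable and equals one near the origin. Set $S_j=0$ for $j<0$, and
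\[
 \Delta_j:=S_j-S_{j-1},\qquad \norm f_{B^s_p}:=\sup_j2^{js}\norm{\Delta_jf}_{L^p(\G)},\qquad \Cc^s:=B^s_\infty .
\]
We use the following facts from \cite[Chapter~2]{BCD}, whose proofs are unchanged under this scaling:
\begin{gather}
 L^p\subset B^0_p,\qquad B^s_p\subset L^p\ \ (s>0),\qquad B^s_p\subset B_{p'}^{s-d/p+d/p'}\ \ (p\le p'),\label{eq:embed}\\
 \norm f_{B^s_p}\asymp\norm f_{L^p}+\sup_{z\ne0}|z|^{-s}\norm{f(\cdot-z)-f}_{L^p}\qquad(0<s<1).\label{eq:diff}
\end{gather}
If each $f_j$ has spectrum in an annulus of scale $2^j$, or in a ball of that scale and $s>0$, then $\norm{\sum_jf_j}_{B^s_p}\lesssim\sup_j2^{js}\norm{f_j}_{L^p}$. Also $\sup_t\norm{f(t)}_{C^s}\lesssim\norm f_{\Cc^s}$ for $s>0$.

\smallskip
\paragraph{\bfseries Paraproducts.}
Fix $j_0$ so large that $S_{j-j_0}f\,\Delta_jg$ has spectrum in an annulus of scale $2^j$. Then $fg=f\prec g+f\succeq g$, where
\[
 f\prec g:=\sum_jS_{j-j_0}f\,\Delta_jg,\qquad f\succeq g:=\sum_i\Delta_if\,S_{i+j_0-1}g .
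\]
Since $0<\delta-\beta<\mu$, the summation property above gives, for $s<0$,
\begin{align}
 \norm{f\prec\zeta}_{\Cc^{\beta-\delta}}&\lesssim\norm f_\infty\norm\zeta,&
 \norm{f\prec\zeta}_{\Cc^{s+\beta-\delta}}&\lesssim\norm f_{\Cc^s}\norm\zeta,\label{eq:bony1}\\
 \norm{f\succeq g}_{B^\mu_p}&\lesssim\norm f_{B^\mu_p}\norm g_\infty,&
 \norm{f\succeq\zeta}_{B_p^{\mu+\beta-\delta}}&\lesssim\norm f_{B^\mu_p}\norm\zeta.\label{eq:bony2}
\end{align}

\begin{lemma}[Kernel bounds]\label{lem:kernel}
For $0\le a<1$,
\[
 \int_\G|z|^a|\Delta_jP|\dd z\lesssim2^{-j(\gamma+a)},\qquad \int_\G|z|^a|\Delta_j\partial_xP|\dd z\lesssim2^{-j(\delta+a)}.
\]
In particular, $\Ic:B^s_p\to B^{s+\gamma}_p$ and $\Kc:B^s_p\to B^{s+\delta}_p$ are bounded for all $s$ and $p$.
\end{lemma}

\begin{proof}
By periodization it suffices to work on $\R^2$, with $\mathsf p_t$ the stable density on $\R$. Then $P=\sum_{i\ge0}P_i$, where $P_i(t,x)=2^iP_0(2^{i\gamma}t,2^ix)$ and $P_0=(\omega(t)-\omega(2^\gamma t))\mathsf p_t(x)$. The function $P_0$ is smooth and compactly supported in $t>0$, and all its derivatives are $O((1+|x|)^{-1-\gamma})$. Hence $\int|z|^a|\Delta_jP_i|$ is $O(2^{-i\gamma-ja})$ for $i\ge j$. For $i<j$ it is $O(2^{-i(\gamma+a)-k(j-i)})$ for every $k$. Summing in $i$ gives the first bound. A spatial derivative of the $j$th block costs a factor $2^j$, which gives the second.
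\end{proof}

\begin{lemma}[Classical facts]\label{lem:classical}\leavevmode
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $e\in C([s,t];C^1(\T))$ solves $\Lg e=ce_x+F$ with $c,F$ bounded, then $\max e(t)\le\max e(s)+\int_s^t\sup_xF$.
\item If $\Lg D=\partial_x(cD)$ with $c,D$ continuous and smooth in $x$, then $\int_\T D_+\dd x$ is nonincreasing in time.
\item For $f\in C([0,T];C^4)$ and smooth $y(0)$, the equation $\Lg y=\partial_x(f+y)^2$ has a unique classical solution on $[0,T]$. It is smooth in $x$ if $f$ is.
\item The solution map in (iii), and hence $\Phi^\eps_{s,t}$, does not expand $\Xc$-distances between data of equal mean, and it is $2$-Lipschitz on $\Xc$.
\end{enumerate}
\end{lemma}

\begin{proof}
For smooth $e$, part (i) holds because $\Lambda^\gamma e\ge0$ at a maximum point. In general, mollify the equation in space and time; the resulting commutator tends to zero uniformly because $e_x$ is uniformly continuous. Part (ii) follows by testing with the derivative of a convex approximation of the positive part. In (iii), local solutions exist and continue while $y$ is bounded, since $\gamma>1$. The equation $\Lg y=2(f+y)(y_x+f_x)$ and Gronwall's lemma at extremal points bound $y$.

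For (iv), the difference of two solutions of equal mean is $e_x$, where $e$ is periodic and solves the equation in (i) with $F=0$. So $\osc e$ does not increase. By (ii), adding a constant $a$ to the datum moves the solution by at most $|a|$ in $L^1$, hence by at most $2|a|$ in $\Xc$.
\end{proof}

\paragraph{\bfseries The linear solution.}
The Fourier modes of $X$ are Ornstein--Uhlenbeck processes with variance $O(|n|^{-1-2(q-\delta)})$. As $\beta<q$, Kolmogorov's criterion shows that $X^\eps\to X$ in $L^k(\Omega;C([0,T_*];C^{\beta-\delta}))$ for all finite $k$ and $T_*$, and that
\begin{equation}\label{eq:X}
 \sup_{\eps,\ s\ge0}\ \Bigl\|\sup_{s\le t\le s+2}\norm{X^\eps(t)}_{C^{\beta-\delta}}\Bigr\|_{L^k(\Omega)}\lesssim\sqrt k .
\end{equation}

\section{Stochastic estimates for the enhancement}\label{app:stoch}

Choose $\theta\in(0,\frac12)$ so small that $\alpha_1:=\alpha_0+\gamma\theta\le\min\{1,\alpha-\theta\}$. For a rapidly decreasing real even multiplier $\rho$, write $f_\rho:=\Ic(\one_T\Lambda^{1-\alpha}\rho(D)\xi)$. This is a centred Gaussian element of $E$.

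\begin{lemma}[Gaussian bound]\label{lem:gauss}
Let $\Tc:B^\mu_{p_0}\to\Cc^{s+\kappa}$ be linear and bounded. For $k\ge1$,
\[
 \Bigl\|\sum_j2^{js}\norm{\Delta_j\Tc f_\rho}_\infty\Bigr\|_{L^k(\Omega)}\lesssim\sqrt k\,T^\theta[\rho]\,\norm\Tc_{\rm op}.
\]
\end{lemma}

\begin{proof}
Let $v\in L^2(\G)$ be supported in the window. On each spatial mode, its Fourier coefficients in time are bounded by $\sqrt T$ times the $L^2$ norm of that mode. The $j$th block contains $O(2^{j\gamma})$ time frequencies, so
\[
 \norm{\Delta_jv}_{L^2}\lesssim\min\{1,(2^{j\gamma}T)^{1/2}\}\norm v_{L^2}\le(2^{j\gamma}T)^\theta\norm v_{L^2}.
\]
On this block $|n|^{1-\alpha}|\rho(n)|\lesssim[\rho]2^{j(1-\alpha_1)}$. Lemma~\ref{lem:kernel} and \eqref{eq:chain} now give
\[
 \norm{\Ic\Lambda^{1-\alpha}\rho(D)v}_{B^\mu_{p_0}}\lesssim\norm{\Ic\Lambda^{1-\alpha}\rho(D)v}_{B_2^{\alpha_0+\delta}}\lesssim T^\theta[\rho]\norm v_{L^2}.
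\]
The functions on the left, with $\norm v_{L^2}\le1$, form the Cameron--Martin unit ball of $f_\rho$. Since $E\subset B^\mu_{p_0}$, each $\Delta_j\Tc f_\rho(z)$ is a centred Gaussian variable, with standard deviation $O(2^{-j(s+\kappa)}T^\theta[\rho]\norm\Tc_{\rm op})$. For $k\ge2d/\kappa$, integrate its $k$th moment over $z\in\G$, apply Bernstein's inequality $\norm{\Delta_jg}_\infty\lesssim2^{jd/k}\norm{\Delta_jg}_{L^k}$, and sum over $j$. Smaller $k$ follow from Jensen's inequality.
\end{proof}

For a map $F$ between Banach spaces, set $|\nabla F|(f;g):=\limsup_{\tau\to0}\norm{F(f+\tau g)-F(f)}/|\tau|$. The next lemma is a form of \cite[Theorem~2.2]{Pis}, and we recall its proof.

\begin{lemma}[Maurey--Pisier]\label{lem:pisier}
Let $f,f'$ be independent copies of a centred Gaussian element of a separable Banach space, and let $F$ be bounded and locally Lipschitz, with values in a Banach space. For $k\ge1$,
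\[
 \bigl(\E\norm{F(f)-\E F(f)}^k\bigr)^{1/k}\le\tfrac\pi2\bigl(\E\,|\nabla F|(f;f')^k\bigr)^{1/k}.
\]
\end{lemma}

\begin{proof}
Let $f_\vartheta=f\sin\vartheta+f'\cos\vartheta$. Then $\norm{F(f)-F(f')}\le\int_0^{\pi/2}|\nabla F|(f_\vartheta;\partial_\vartheta f_\vartheta)\dd\vartheta$. Each pair $(f_\vartheta,\partial_\vartheta f_\vartheta)$ has the law of $(f,f')$. Conclude by the inequalities of Minkowski and Jensen.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:enh}]
Let $f=f_\rho$ be the random input, so that $[\rho]\lesssim1$. Let $f'$ be an independent copy, and let $\E'$ denote expectation over the primed variables. When $f$ is fixed, $\Tc_\zeta$ is a deterministic operator. So \eqref{eq:DZ}, \eqref{eq:bony1} and Lemma~\ref{lem:gauss} give
\begin{equation}\label{eq:DZbound}
 \bigl(\E'\norm{DZ(f)f'}^k\bigr)^{1/k}\lesssim\sqrt k\,T^\theta\qquad\text{whenever }\norm{Z(f)}\le\eta_0 .
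\end{equation}

\emph{Symmetry.}
The law of $f$ is invariant under spatial translations and under $f(t,x)\mapsto-f(t,-x)$. Translations of $f$ translate $Z$. The reflection maps $(\zeta,H)$ to $(-\zeta(t,-x),H(t,-x))$. Both operations preserve $\norm Z$.

Let $\chi$ be the piecewise affine function equal to one on $[0,\eta_0/2]$ and to zero on $[\eta_0,\infty)$, and put $F:=\chi(\norm Z)Z$. By translation invariance, $\E F$ does not depend on $x$. Its first component is odd in $x$, and its second has zero spatial mean. Hence $\E F=0$.

\emph{Proof of \eqref{eq:tail}.}
Let $G:=\min\{\norm Z,\eta_0\}$. Both $|\nabla F|$ and $|\nabla G|$ are at most $3\cdot\one_{\{\norm Z\le\eta_0\}}\norm{DZ(f)f'}$. Lemma~\ref{lem:pisier} and \eqref{eq:DZbound} give
\begin{equation}\label{eq:FG}
 \E\norm F\le CT^\theta,\qquad \norm{G-\E G}_{L^k(\Omega)}\le C\sqrt k\,T^\theta .
\end{equation}
The same bounds hold with $\lambda f$ in place of $f$, for $0\le\lambda\le1$. The function $\lambda\mapsto\E G(\lambda f)$ is continuous and vanishes at $0$. Suppose that it equals $\eta_0/4$ for some $\lambda$. If $T_0$ is small, the second bound shows that $G(\lambda f)\in[\eta_0/8,3\eta_0/8]$ with probability at least $1/2$. On this event $\norm{F(\lambda f)}\ge\eta_0/8$, which contradicts the first bound for small $T_0$. Therefore $\E G(f)<\eta_0/4$. Markov's inequality, applied to the second bound in \eqref{eq:FG} with $k$ a small multiple of $T^{-2\theta}$, now gives \eqref{eq:tail}.

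\emph{Proof of \eqref{eq:cauchy}.}
Apply Lemma~\ref{lem:pisier} to the pair $(f_1,f_2)=(f_{\rho_1},f_{\rho_2})$ and to
\[
 F:=\chi(\norm{Z_1})\chi(\norm{Z_2})(Z_1-Z_2).
\]
The multipliers are even, so the pair has the symmetries above and $\E F=0$. The quantity $|\nabla F|$ vanishes outside $\mathcal G:=\{\norm{Z_1},\norm{Z_2}\le\eta_0\}$. On $\mathcal G$ it is at most
\[
 \norm{DZ(f_1)f_1'-DZ(f_2)f_2'}+\tfrac2{\eta_0}\norm{Z_1-Z_2}\bigl(\norm{DZ(f_1)f_1'}+\norm{DZ(f_2)f_2'}\bigr).
\]
For the first term, use \eqref{eq:DZ} and the identities
\begin{align*}
 \Tc_{\zeta_1}f_1'-\Tc_{\zeta_2}f_2'&=(\Tc_{\zeta_1}-\Tc_{\zeta_2})f'_1+\Tc_{\zeta_2}f'_{\rho_1-\rho_2},\\
 \mathsf j_1\prec\zeta_1-\mathsf j_2\prec\zeta_2&=(\mathsf j_1-\mathsf j_2)\prec\zeta_1+\mathsf j_2\prec(\zeta_1-\zeta_2).
\end{align*}
Proposition~\ref{prop:response}, Lemma~\ref{lem:gauss} and \eqref{eq:DZbound} then give
\[
 \E'|\nabla F|\lesssim\one_{\mathcal G}\bigl(T^\theta\norm{Z_1-Z_2}+[\rho_1-\rho_2]\bigr).
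\]
Put $\mathcal D:=\E[\one_{\mathcal G}\norm{Z_1-Z_2}]\le2\eta_0$. Since $F=Z_1-Z_2$ when both norms are at most $\eta_0/2$, \eqref{eq:tail} yields
\[
 \mathcal D\le\E\norm F+Ce^{-cT^{-2\theta}}\le CT^\theta\mathcal D+C[\rho_1-\rho_2]+Ce^{-cT^{-2\theta}}.
\]
After decreasing $T_0$, the first term on the right is absorbed on the left.
\end{proof}

\end{document}
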